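# Embedded $H$-Surfaces in Closed Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension $3\le n+1\le 7$ contains a closed embedded hypersurface of constant mean curvature $H$, for all but finitely many $H>0$. No assumption is made on the metric. In particular, a closed hyperbolic $3$-manifold contains an embedded $H$-surface for every $H\ge 1$, and for all but finitely many $H\in(0,1)$. We also show that minimizing among disks does not produce embedded $H$-surfaces in general: for $0<H<1/2$, there is a smooth Jordan curve in $S^2_\infty(\mathbf H^3)$ which bounds no properly embedded minimizing $H$-plane.

## 1. Introduction

This paper concerns the existence of *embedded* hypersurfaces with a given constant mean curvature $H$. Coskunuzer [C3] studied this problem for planes in $\mathbf H^3$, with the aim of finding embedded $H$-surfaces in quasi-Fuchsian manifolds. We consider it in closed manifolds, where no barriers at infinity are available.

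For $H=0$, embedded solutions exist by the work of Almgren, Pitts [Pi] and Schoen–Simon [SS]. For $H>0$, the maximum principle allows two sheets to touch from their concave sides. The min-max theorem of Zhou and Zhu [ZZ1] gives an $H$-hypersurface for every $H$, but it may touch itself in this way. The same holds for the Allen–Cahn construction [BWi]. The solutions of controlled topology in [CZ, GL] are branched immersions.

Embedded solutions are known for large $H$ [Ye, PX], and near nondegenerate two-sided minimal hypersurfaces. The result closest to ours is due to Bellettini and Workman [BW], who obtained them for every $H$ when the Ricci curvature is positive. We remove the curvature assumption.

**Theorem 1.1.** *Let $M^{n+1}$ be a closed Riemannian manifold with $3\le n+1\le 7$. There is a finite set $\mathcal E\subset(0,\infty)$ such that, for every $H\in(0,\infty)\setminus\mathcal E$, $M$ contains a smooth, closed, connected, embedded $H$-hypersurface of Morse index at most one. Every $H\in\mathcal E$ satisfies $nH^2\le-\min \mathrm{Ric}$.*

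**Corollary 1.2.** *Let $M$ be as above.*

1. *If $M$ is hyperbolic, it contains a closed embedded $H$-hypersurface for every $H\ge1$, and for all but finitely many $H\in(0,1)$.*
2. *If $\mathrm{Ric}\ge0$, it contains one for every $H>0$.*

We do not know whether $\mathcal E$ can always be taken to be empty.

The proof has three parts. First, if an unstable min-max hypersurface touches itself, we open a neck at the touching point and pass it with less energy. Using a touching point to build a cheaper path is the idea of [BW], and is related to the catenoid estimate [KMN]. Second, we descend on both sides, and either complete the path or find a stable embedded solution. Similar alternatives for minimal hypersurfaces appear in [MN, So]. Third, we show that *stable* touching hypersurfaces of bounded area occur for only finitely many $H$.

Opening a neck changes the topology. Our second result shows that one cannot fix the topology and minimize instead.

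**Theorem 1.3.** *For every $H\in(0,1/2)$, there is a smooth oriented Jordan curve in $S^2_\infty(\mathbf H^3)$ which bounds no properly embedded minimizing $H$-plane.*

This contradicts the main theorem of [C1] and [C3, Theorem 1.1] as stated, since these assert that an embedded *minimizing* $H$-plane always exists. Their proofs rely on the embeddedness theorem for minimizing $H$-disks in [C2]. We use no result of these three papers. Our curve consists of two circles joined by a thin bridge, as in the bridge principle at infinity of Martín and White [MW].

Section 2 collects the definitions and the results we quote. Theorem 1.1 and Corollary 1.2 are proved in Section 3, and Theorem 1.3 in Section 4. Section 5 discusses what remains open.

## 2. Preliminaries

### 2.1. $H$-hypersurfaces

Let $M^{n+1}$ be closed and connected, with $2\le n\le6$. An *$H$-hypersurface* is an immersion $\iota:\Sigma^n\to M$ of a closed manifold, with a unit normal $\nu$ satisfying $\operatorname{div}_\Sigma\nu=nH$. Thus small spheres have $H>0$ for the outward normal. We write $c=nH$.

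Put $\psi(x,r)=\exp_{\iota(x)}(r\nu(x))$. This is a local diffeomorphism for small $|r|$. For a $C^2$-small function $f$, let $\Sigma_f$ be the graph $x\mapsto\psi(x,f(x))$, and let $h(f)$ be $n$ times its mean curvature. The linearization of $h$ at $0$ is $-J$, where
$$J=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu).$$
The *index* of $\Sigma$ is the index of $Q(f)=-\int_\Sigma fJf$, with no volume constraint. We call $\Sigma$ *stable* if its index is zero. Taking $f=1$ shows that a stable $H$-hypersurface satisfies
$$\int_\Sigma |A|^2+\mathrm{Ric}(\nu,\nu)\le0,\qquad\text{and hence}\qquad nH^2\le-\min\mathrm{Ric}. \tag{2.1}$$

**Definition 2.1.** Let $H>0$. An $H$-hypersurface is *almost embedded* if the following holds whenever $\iota(x)=\iota(y)$ and $x\neq y$. We have $\nu(y)=-\nu(x)$, and near this point the sheet through $y$ lies weakly on the side of the sheet through $x$ into which $\nu(x)$ points. It is *touching* if it is connected and almost embedded, but not embedded.

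### 2.2. Min-max theory

For a set $E\subset M$ of finite perimeter $P(E)$ and volume $|E|$, let
$$\mathcal A(E)=P(E)-c|E|.$$
A *path* is a family of such sets which is continuous in the $\mathbf F$-topology. This means that the sets vary continuously in $L^1$, and their boundaries vary continuously as varifolds. Let $L$ be the infimum of $\max\mathcal A$ over all paths from $\emptyset$ to $M$.

The sublevel sets of a Morse function give $L\le\omega$, with $\omega$ independent of $H$. So every set with $\mathcal A\le L$ has perimeter at most
$$\Lambda_H=\omega+nH|M|.$$

The following theorem is due to Zhou and Zhu. See [Zh, §1] and [De] for the formulation with continuous paths.

**Lemma 2.2** [ZZ1, ZZ2] (Min-max). *Let $H>0$. Then $L>0$, and there is an open set $\Omega$ with $\mathcal A(\Omega)=L$ whose boundary is a nonempty, smooth, almost embedded $H$-hypersurface $\Sigma$. The normal $\nu$ points out of $\Omega$, and $P(\Omega)=\mathrm{Area}(\Sigma)$.*

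In these papers, almost embedded means that the sheets through a point are ordered. Since $\Sigma$ bounds $\Omega$ with multiplicity one, $\Omega$ and its complement alternate between the sheets. By the maximum principle, $\Omega$ cannot lie between two tangent sheets. Hence a point has at most two preimages, and near a double point $M\setminus\Omega$ is the region between the two sheets. This gives Definition 2.1.

The next lemma combines the discrete interpolation lemma of [ZZ1, Appendix A] with the Almgren extension of a fine discrete path [Zh, §1].

**Lemma 2.3** (Interpolation). *Given $\Lambda,\eta>0$, there is $\delta>0$ with the following property. If $P(E_0),P(E_1)\le\Lambda$ and $|E_0\triangle E_1|<\delta$, then $E_0$ and $E_1$ are joined by a path along which $\mathcal A\le\max\{\mathcal A(E_0),\mathcal A(E_1)\}+\eta$.*

**Lemma 2.4** [Mo], [ZZ1, §2] (Regularity). *Suppose that each point of $\partial E$ has a neighborhood in which $E$ minimizes $\mathcal A$ among compactly supported modifications. Then $\partial E$ is a smooth embedded $H$-hypersurface, or is empty.*

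**Lemma 2.5** [SS], [ZZ1, §2] (Compactness). *Let $\Sigma_k$ be connected, stable, almost embedded $H_k$-hypersurfaces, with $H_k$ and $\mathrm{Area}(\Sigma_k)$ bounded. Then their second fundamental forms are uniformly bounded.*

Consequently, a subsequence can be written as graphs $\Sigma_{f_k}$ over a closed, connected, stable, immersed $H_\infty$-hypersurface $\Sigma$. Here $H_\infty\ge0$, and $f_k\to0$ smoothly.

### 2.3. $H$-planes in $\mathbf H^3$

We follow the definitions of [C3, §2]. Let $\Gamma\subset S^2_\infty(\mathbf H^3)$ be a Jordan curve, and let $0<H<1$. A properly embedded $H$-plane $\mathcal P$ bounded by $\Gamma$ has asymptotic boundary $\Gamma$, and divides $\mathbf H^3$ into regions $U$ and $W$, one adjacent to each component of $S^2_\infty\setminus\Gamma$. The mean curvature vector points into $W$. The orientation of $\Gamma$ prescribes which component belongs to $W$.

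The plane is *minimizing* if each compact subdisk minimizes
$$\mathcal I_H=\mathrm{Area}+2H\,\mathrm{Vol}$$
among piecewise smooth maps of the disk with the same boundary. Here $\mathrm{Vol}$ is the oriented volume on the side of $U$, which is defined up to an additive constant. By Morrey's lemma on almost conformal parametrizations, this is equivalent to the definition using the Dirichlet energy.

A minimizing $H$-plane is stable. Its second fundamental form is therefore bounded by a universal constant [RST].

## 3. Existence of Embedded $H$-Hypersurfaces

Fix $H>0$. Write $E\sim E'$ if $E$ and $E'$ are joined by a path along which $\mathcal A<L$. By the definition of $L$,
$$\emptyset\not\sim M. \tag{3.1}$$
Notice that the endpoints of an $L^1$-continuous family with $\sup\mathcal A<L$ are equivalent. To see this, subdivide the family and apply Lemma 2.3.

We first show that one can always descend to a local minimum.

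**Lemma 3.1.** *Let $\mathcal A(N)<L$, and let $\mathcal K$ be either the class of subsets of $N$ or the class of sets containing $N$. There are $E\in\mathcal K$ with $E\sim N$, and $\delta>0$, such that*
$$\mathcal A(E)\le\mathcal A(F)\quad\text{for all }F\in\mathcal K\text{ with }|E\triangle F|<\delta.$$

*Proof.* Put $a=\mathcal A(N)$, and take $\delta$ from Lemma 2.3 with $\Lambda=\Lambda_H$ and $\eta=(L-a)/2$. Any two sets with $\mathcal A\le a$ at $L^1$-distance less than $\delta$ are then equivalent.

Let $m$ be the infimum of $\mathcal A$ on $\{F\in\mathcal K: F\sim N\}$. Choose a minimizing sequence $E_k$ with $\mathcal A(E_k)\le a$. A subsequence converges in $L^1$ to some $E\in\mathcal K$, and $\mathcal A(E)\le m$. For large $k$ we have $E\sim E_k\sim N$, so $\mathcal A(E)=m$.

If $F\in\mathcal K$ satisfied $|E\triangle F|<\delta$ and $\mathcal A(F)<m$, then $F\sim E\sim N$. This contradicts the definition of $m$. $\square$

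**Proposition 3.2.** *Let $\Sigma=\partial\Omega$ be as in Lemma 2.2, and suppose that every component of $\Sigma$ is unstable. If $\Sigma$ is not embedded, or if its index is at least two, then $M$ contains a stable embedded $H$-hypersurface of area at most $\Lambda_H$.*

*Proof.* We begin by associating a set to each small graph over $\Sigma$. Some care is needed, because the graphs may cross themselves.

For $q\in M$, let $u_f(q)$ be $\chi_\Omega(q)$ plus the number of pairs $(x,r)$ with $\psi(x,r)=q$ and $r$ between $0$ and $f(x)$, each counted with the sign of $r$. Put
$$\Omega_f=\{u_f\ge1\}.$$
The function $u_f$ is integer valued and depends continuously on $f$ in $L^1$. Hence so does $\Omega_f$.

**Claim 1.** $\mathcal A(\Omega_f)\le L+\frac12Q(f)+O(\|f\|_{C^2}^3)$.

*Proof of Claim 1.* By the divergence theorem, $-Du_f$ is the push-forward of the vector area measure of $\Sigma_f$. So $\int|Du_f|\le\mathrm{Area}(\Sigma_f)$. The coarea formula gives
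$$\mathrm{Area}(\Sigma_f)-c\int u_f\ \ge\ \sum_{j\ge1}\mathcal A(\{u_f\ge j\})+\sum_{j\ge1}\Big(P(\{u_f\le-j\})+c\,|\{u_f\le -j\}|\Big).$$
For $j\ge2$, the set $\{u_f\ge j\}$ lies in a thin neighborhood of $\Sigma$. It has small volume, so $\mathcal A\ge0$ on it by the isoperimetric inequality. Thus the right side is at least $\mathcal A(\Omega_f)$.

The left side is the usual area-minus-volume functional of the immersion $\Sigma_f$. At $f=0$ it has value $L$, first variation zero, and second variation $Q$. Claim 1 follows.

Let $\varphi>0$ be a first eigenfunction of $J$ on each component of $\Sigma$. Every component is unstable, so $J\varphi>0$ and $Q(\varphi)<0$. For small $t>0$, we have
$$h(t\varphi)<c<h(-t\varphi),\qquad \mathcal A(\Omega_{\pm t\varphi})<L. \tag{3.2}$$

**Claim 2.** For small $t>0$, $\Omega_{-t\varphi}\sim\Omega_{t\varphi}$.

*Proof of Claim 2.* Suppose first that the index is at least two. Then $\varphi$ lies in a two-dimensional space on which $Q$ is negative definite. Join $\varphi$ to $-\varphi$ by a half circle $f_\theta$ in this space. By Claim 1, the family $\Omega_{tf_\theta}$ proves the claim.

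Now suppose that $\Sigma$ has a double point $p$. Take normal coordinates $(x',x_{n+1})$ at $p$ in which the two sheets are tangent to $\{x_{n+1}=0\}$. Near $p$,
$$M\setminus\Omega=\{a(x')\le x_{n+1}\le b(x')\},\qquad |a|,|b|\le C|x'|^2.$$
Let $T_\rho$ be the part of this region with $|x'|<\rho$.

Suppose that a set $E$ agrees with $\Omega$ in a fixed neighborhood of $p$. Adding $T_\rho$ to $E$ removes two disks of radius $\rho$ from its boundary, adds a wall of area $O(\rho^{n+1})$, and increases its volume. So there are $\gamma,\rho_0>0$, independent of $E$, with
$$\mathcal A(E\cup T_\rho)\le\mathcal A(E)-\gamma\rho^n\qquad(0\le\rho\le\rho_0). \tag{3.3}$$

Points have zero capacity, since $n\ge2$. Hence there is a smooth function $\varphi_0$ which vanishes near both preimages of $p$, and is so close to $\varphi$ in $W^{1,2}$ that $Q<0$ on the segment from $\varphi$ to $\varphi_0$. For small $t$ and $|s|\le t$, the sets $\Omega_{s\varphi_0}$ agree with $\Omega$ in a fixed neighborhood of $p$. Choose $\rho_0$ for this neighborhood.

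Consider the following $L^1$-continuous family.

1. Move from $\Omega_{-t\varphi}$ to $\Omega_{-t\varphi_0}$ along the segment.
2. Add $T_\rho$, with $\rho$ increasing from $0$ to $\rho_0$.
3. Move through $\Omega_{s\varphi_0}\cup T_{\rho_0}$, with $s$ increasing from $-t$ to $t$.
4. Decrease $\rho$ to $0$.
5. Move from $\Omega_{t\varphi_0}$ to $\Omega_{t\varphi}$ along the segment.

By Claim 1 and (3.3), we have $\mathcal A\le L-\gamma\rho_0^n$ in the third stage. In the other stages, $\mathcal A\le L-\gamma't^2$ for some $\gamma'>0$. Claim 2 follows.

**Claim 3.** Either $M$ contains a stable embedded $H$-hypersurface of area at most $\Lambda_H$, or $\Omega_{t\varphi}\sim M$ and $\Omega_{-t\varphi}\sim\emptyset$.

*Proof of Claim 3.* Let
$$N=\Omega_{t\varphi}=\Omega\cup\psi(\{0\le r\le t\varphi\}),$$
where sets are identified up to measure zero. This set contains a neighborhood of $\overline\Omega$, and its frontier lies on $\Sigma_{t\varphi}$. Apply Lemma 3.1 to the sets containing $N$, and let $E$ be the resulting set. We show that $E$ contains a neighborhood of $\overline N$.

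Take a small embedded disk $D$ in $\Sigma_{t\varphi}$. Use Fermi coordinates $(y,r)$ over $D$, with $r$ increasing in the direction of the normal. For small $|r|$, the side $\{r<0\}$ lies in $N$.

Let $\beta\ge0$ be a $C^2$-small function, compactly supported in $D$ and positive at its center. Let $X$ be the upward unit normal field of the hypersurfaces $r-\beta(y)=\text{const}$. By (3.2), $\operatorname{div}X<c$ near $D$.

Put $G=\{0<r<\beta(y)\}$. The boundary of $G\setminus E$ consists of a part of the graph of $\beta$, on which $X$ is the outward normal, and a part of $\partial E$. The divergence theorem on $G\setminus E$ gives
$$P(E\cup G)-P(E)\le\int_{G\setminus E}\operatorname{div}X.$$
Therefore $\mathcal A(E\cup G)<\mathcal A(E)$ unless $|G\setminus E|=0$. We may assume that $|G|<\delta$, so Lemma 3.1 forces $G\subset E$. Since $D$ was arbitrary, $E$ contains a neighborhood of $\overline N$.

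The constraint is thus inactive near $\partial E$. By Lemma 2.4, $\partial E$ is a smooth embedded $H$-hypersurface or is empty. In the first case it is stable, by the local minimality of $E$, and its area is at most $\Lambda_H$. In the second case $E=M$, and so $\Omega_{t\varphi}\sim M$.

For $\Omega_{-t\varphi}$, apply Lemma 3.1 to its subsets, and repeat the argument for the complements. This replaces $c$ by $-c$ and $\nu$ by $-\nu$, and uses the inequality $h(-t\varphi)>c$. We obtain either a stable embedded $H$-hypersurface of area at most $\Lambda_H$, or $\Omega_{-t\varphi}\sim\emptyset$. Claim 3 follows.

The second alternative in Claim 3, together with Claim 2, would give $\emptyset\sim M$. This contradicts (3.1), and the proposition is proved. $\square$

It remains to deal with stable components. The point is that nearby stable hypersurfaces of constant mean curvature are strictly ordered, so they cannot both touch themselves at nearly the same place.

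**Proposition 3.3.** *Given $\Lambda>0$, there are only finitely many $H>0$ for which $M$ contains a stable touching $H$-hypersurface of area at most $\Lambda$.*

*Proof.* Suppose that $\Sigma_k$ are such hypersurfaces, with distinct mean curvatures $H_k$. The $H_k$ are bounded by (2.1). By Lemma 2.5, we may assume that $\Sigma_k=\Sigma_{f_k}$, where $\Sigma$ is connected and stable, and $f_k\to0$ smoothly. The limiting mean curvature is allowed to be zero.

Each $\Sigma_k$ has a double point with preimages $x_k\ne y_k$. Passing to a subsequence, we may assume that $x_k\to x$ and $y_k\to y$. The graphs are injective on disks of a fixed size, so $x\ne y$. Moreover, $\iota(x)=\iota(y)$ and $\nu(y)=-\nu(x)$.

**Step 1.** *For infinitely many $k$, the function $w_k=f_{k+1}-f_k$ has no zero.*

Subtracting the equations $h(f_k)=nH_k$ gives
$$J_kw_k=-n(H_{k+1}-H_k),$$
where $J_k$ are linear elliptic operators whose coefficients converge smoothly to those of $J$. Divide by $\max\{\|w_k\|_\infty,|H_{k+1}-H_k|\}$, which is positive. By the Schauder estimates, a subsequence converges in $C^2$ to a function $v$ with $Jv=-\kappa$ for a constant $\kappa$. The normalization shows that $(v,\kappa)\ne(0,0)$, and hence $v\not\equiv0$.

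If $\Sigma$ is strictly stable, then $v=\kappa(-J)^{-1}1$, and $(-J)^{-1}1>0$ by the maximum principle. Otherwise, the kernel of $J$ is spanned by a positive function. Integrating against it gives $\kappa=0$, so $v$ is a multiple of this function. In both cases $v$ has no zero, and Step 1 follows.

**Step 2.** *Comparing the gaps.*

Use Fermi coordinates over a small disk $D\subset\Sigma$ centered at $x$, with height increasing in the direction of $\nu$. For large $k$, the sheets of $\Sigma_k$ near $x$ and near $y$ are graphs over $D$, of functions $a_k=f_k$ and $b_k$. The gap $g_k=b_k-a_k$ vanishes at $x_k$.

By Definition 2.1, $g_k\ge0$ near each of its zeros. So $\{g_k<0\}$ is both open and closed in $D$, and it does not contain $x_k$. Therefore
$$g_k\ge0\quad\text{on }D\text{, for all large }k.$$

By Step 1, there are large indices $k,l$ with $f_l>f_k$ on $\Sigma$. Then $a_l>a_k$. The normal points downward on the sheet near $y$, so $b_l<b_k$. Hence $g_l(x_k)<g_k(x_k)=0$, which is a contradiction. $\square$

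We can now prove the main result.

*Proof of Theorem 1.1.* We may assume that $M$ is connected. Let $\mathcal E$ be the set of $H>0$ for which $M$ contains a stable touching $H$-hypersurface of area at most $\Lambda_H$. By (2.1), every $H\in\mathcal E$ satisfies $nH^2\le-\min\mathrm{Ric}$. In particular, $\Lambda_H$ is bounded on $\mathcal E$, so $\mathcal E$ is finite by Proposition 3.3.

Let $H\notin\mathcal E$, and let $\Sigma$ be given by Lemma 2.2. If $\Sigma$ has a stable component, then this component is not touching, so it is embedded.

Otherwise every component is unstable, and Proposition 3.2 applies. Either $\Sigma$ is embedded of index one, and hence connected, or $M$ contains a stable embedded $H$-hypersurface. In the latter case we take one of its components. $\square$

**Remark 3.4** (Area bound). The hypersurface obtained has area at most $\omega+nH|M|$. If $M$ contains no stable $H$-hypersurface, then the min-max hypersurface itself is connected, embedded and of index one.

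### 3.1. Hyperbolic manifolds

*Proof of Corollary 1.2.* If $\mathrm{Ric}\ge0$, then $\mathcal E=\emptyset$ by Theorem 1.1.

If $M$ is hyperbolic, then $\mathcal E\subset(0,1]$. A stable $1$-hypersurface would be totally umbilic, by (2.1) and the inequality $|A|^2\ge nH^2$. It would therefore be a compact quotient of a horosphere. This is impossible, since $\pi_1(M)$ has no parabolic elements. So $1\notin\mathcal E$. $\square$

## 4. Minimizing $H$-Planes in $\mathbf H^3$

In this section we prove Theorem 1.3. Fix $H\in(0,1/2)$, and put
$$\tau=\tanh^{-1}H,\qquad s=\sinh\tau=H\cosh\tau.$$
We use the upper half-space model, with coordinates $(x,z)$, where $x=x_1+ix_2=re^{i\theta}$ and $z>0$.

Choose $R$ with $1<R<e^{2\tau}$. For small $\epsilon>0$, remove the strip $\{x_1>0,\ |x_2|\le\epsilon/2\}$ from the annulus $\{1<r<R\}$, and round off the four corners at a fixed small scale. Call the resulting disk $\Omega_\epsilon$, and let $\Gamma_\epsilon=\partial\Omega_\epsilon$.

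Let $\widetilde\Gamma_\epsilon$ be the lift of $\Gamma_\epsilon$ to the universal cover of $\mathbb C\setminus\{0\}$ on which $0<\theta<2\pi$. The two sides of the slit are far apart in this cover. So we can arrange that the $\widetilde\Gamma_\epsilon$ form a smooth family of embedded curves *up to and including $\epsilon=0$*. We fix a closed interval $I$, of length $\ell$, such that the segments $I\times\{\pm\epsilon/2\}$ lie in the interior of the straight parts of $\Gamma_\epsilon$.

Orient $\Gamma_\epsilon$ so that $\Omega_\epsilon$ is on the side of $U$.

*Proof of Theorem 1.3.* Suppose that $\mathcal P$ is a properly embedded minimizing $H$-plane bounded by $\Gamma_\epsilon$. We reach a contradiction when $\epsilon$ is small. All constants below are independent of $\epsilon$ and $\mathcal P$.

**Step 1.** *The closure of $U$ misses the vertical axis $\{x=0\}$.*

For a round disk $\Delta\subset S^2_\infty$, consider the signed distance from the geodesic plane spanning $\partial\Delta$, taken negative on the side of $\Delta$. Let $B^\pm(\Delta)$ be the region where this distance is less than $\pm\tau$. Its boundary is umbilic, with mean curvature $\pm H$ for the outward normal.

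Growing $\Delta$ from a point and applying the maximum principle at a first contact, we obtain
$$B^+(\Delta)\subset W\ \text{ if }\Delta\cap\overline\Omega_\epsilon=\emptyset,\qquad B^-(\Delta)\subset U\ \text{ if }\Delta\subset\Omega_\epsilon. \tag{4.1}$$
The region $B^+(\{r<1\})$ contains the part of the axis with $z<e^\tau$. The region $B^+(\{r>R\})$ contains the part with $z>Re^{-\tau}$. Since $R<e^{2\tau}$, they cover the axis. Step 1 follows.

**Step 2.** *There is $z_0>0$ such that $\mathcal P\cap\{z\le z_0\}$ lifts to a single graph over $\widetilde\Gamma_\epsilon\times(0,z_0]$, with estimates independent of $\epsilon$.*

Since $\mathcal P$ is a properly embedded plane, $\overline U$ is simply connected by van Kampen's theorem. By Step 1, it lifts to the universal cover of the complement of the axis. Denote the lifts of $U$ and $\mathcal P$ by $\widetilde U$ and $\widetilde{\mathcal P}$.

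The plane $\mathcal P$ has one end. A connected neighborhood of this end lies so close to $\Gamma_\epsilon$ that it misses the half-plane $\{\theta=0\}$. Choose the lift for which $0<\theta<2\pi$ on this neighborhood. Then $\widetilde{\mathcal P}$ is asymptotic to $\widetilde\Gamma_\epsilon$. At infinity, $\widetilde U$ accumulates only on the closed disk bounded by $\widetilde\Gamma_\epsilon$, because the outside of this curve contains points which project to the side of $W$.

The argument for (4.1) now applies in the cover, to small disks on either side of $\widetilde\Gamma_\epsilon$. These curves have tangent disks of a fixed radius $r_0$ on both sides.

Let $\rho$ be the signed Euclidean distance from $\widetilde\Gamma_\epsilon$, positive inside. A point of $\widetilde{\mathcal P}$ with small height lies outside all the barriers, so $|\rho|\le r_0/2$ there. The barriers over the two tangent disks then give
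$$|\rho-sz|\le\frac{\rho^2+z^2}{2r_0}.$$
It follows that
$$\rho=sz+O(z^2)\quad\text{on }\widetilde{\mathcal P}\cap\{z\le z_0\}. \tag{4.2}$$

The region described by (4.2) has hyperbolic thickness $O(z)$, and $\mathcal P$ has uniformly bounded curvature. Hence the tangent planes of $\widetilde{\mathcal P}$ approach those of $\{\rho=sz\}$ as $z\to0$, uniformly in $\epsilon$.

After decreasing $z_0$, the projection of $\widetilde{\mathcal P}\cap\{z\le z_0\}$ to $\widetilde\Gamma_\epsilon\times(0,z_0]$ is a proper local diffeomorphism, and so a finite covering. By embeddedness, its sheets are disjoint graphs. Each graph is an end of $\mathcal P$, so there is exactly one. Step 2 follows.

In particular, the level curve $\mathcal P\cap\{z=z_0\}$ has bounded length. Also, $\mathcal P$ contains two walls $x_2=g_\pm(x_1,z)$ over $I\times(0,z_0]$, with
$$g_\pm=\pm\left(\tfrac\epsilon2+sz\right)+O(z^2),\qquad|\nabla g_\pm|\to s\quad\text{uniformly as }z\to0.$$
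On both walls, the mean curvature vector points into the region between them.

**Step 3.** *Joining the two walls lowers $\mathcal I_H$ by at least a fixed multiple of $1/\epsilon$.*

Define $a$ by $1/a=(1-2H)\cosh\tau$, and consider the block
$$G=\{x_1\in I,\ \ a\epsilon\le z\le z_0/2,\ \ g_-\le x_2\le g_+\}.$$
Let $D=\mathcal P\cap\{z\ge a\epsilon/2\}$, which is a compact disk. Remove from $D$ the two faces of $G$ which lie on the walls, and attach the other four faces. We obtain an oriented surface $D'$ of genus one, with $\partial D'=\partial D$. The oriented volume increases by $\mathrm{Vol}(G)$.

As $\epsilon\to0$, the relevant quantities are as follows.

- The two removed faces have total area $\dfrac\ell\epsilon\left(\dfrac{2\cosh\tau}{a}+o(1)\right)$.
- The bottom face has area $\dfrac\ell\epsilon\left(\dfrac1{a^2}+\dfrac{2s}a+o(1)\right)$.
- The other three faces have area $O(\log(1/\epsilon))$.
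- The volume of the block is
$$\ell\int_{a\epsilon}^{z_0/2}\frac{\epsilon+2sz+O(z^2)}{z^3}\,dz=\frac\ell\epsilon\left(\frac1{2a^2}+\frac{2s}a+o(1)\right).$$

Using $s=H\cosh\tau$ and $1-H-2H^2=(1+H)(1-2H)$, we get
$$\mathcal I_H(D')-\mathcal I_H(D)=\frac{(1+H)\ell}{\epsilon}\left(\frac1{a^2}-\frac{2(1-2H)\cosh\tau}{a}+o(1)\right)=-\frac{(1+H)\ell+o(1)}{a^2\epsilon}.$$

**Step 4.** *The handle can be removed at bounded cost.*

Let $\alpha\subset D'$ be the following simple loop. It crosses the top face of $G$, climbs one wall to height $z_0$, follows the level curve to the other wall, and descends. It crosses the attached annulus exactly once, so it does not separate $D'$. Its length is bounded by Step 2.

Cut $D'$ along $\alpha$, and fill in the two new boundary curves with oppositely oriented copies of a geodesic cone over $\alpha$. The result $D''$ is a map of the disk with boundary $\partial D$. The two cones contribute no oriented volume, and each has area at most the length of $\alpha$. Hence
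$$\mathcal I_H(D'')\le\mathcal I_H(D)-\frac{(1+H)\ell+o(1)}{a^2\epsilon}+C.$$
For small $\epsilon$, this contradicts the minimizing property of $\mathcal P$. $\square$

**Remark 4.1** (The role of $H\ne0$). When $H=0$, the two barriers in Step 1 are disjoint half-spaces. An embedded plane can then follow their boundaries and join them by a thin bridge. When $R<e^{2\tau}$, the barriers overlap, and such a plane would have to cross itself. Reversing the orientation of $\Gamma_\epsilon$ gives the same theorem for $H\in(-1/2,0)$.

## 5. Final Remarks

### 5.1. The exceptional values

A value of $H$ can fail in Theorem 1.1 only if every hypersurface supplied by Lemma 2.2 has a stable touching component. Such a component cannot be pushed to both sides as in (3.2), so the proof of Proposition 3.2 does not apply to it. We know of no closed manifold in which an embedded solution actually fails to exist for some $H$. In closed hyperbolic $3$-manifolds, the question is now reduced to finitely many values in $(0,1)$ for each manifold.

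### 5.2. Higher dimensions

We used $n\le6$ for the smoothness of minimizers and min-max hypersurfaces, and for Lemma 2.5. The result of [BW] holds in all dimensions, with a singular set of codimension seven. An extension of Theorem 1.1 of this kind would require a version of Proposition 3.3 for singular stable hypersurfaces.

### 5.3. The asymptotic $H$-Plateau problem

Theorem 1.3 concerns the word *minimizing*. It does not say that $\Gamma_\epsilon$ bounds no embedded $H$-plane, and it does not affect least area planes. It does show that statements about canonical embedded minimizing $H$-planes, such as the generic uniqueness theorem of [C3], need to be reconsidered for $H\neq0$.

The bound $1/2$ comes from the flat bottom face used in Step 3, and we do not expect it to be sharp. It would be interesting to determine exactly the values of $H$ for which every Jordan curve bounds an embedded minimizing $H$-plane.
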